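\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\begin{document}

\title{A short proof of the stability of the Blaschke-Santal\'o inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convex body of almost maximal volume product is close to an ellipsoid.
We give a short proof of a quantitative form of this fact, with no symmetry
assumption. Bessel's inequality for three polynomials on the ball adds a
remainder term to the Fourier analytic proof of the Blaschke-Santal\'o
inequality by Bianchi and Kelly. This settles the case of almost symmetric
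bodies, and the general case follows by continuity. A supplementary
argument yields the optimal exponent $2/(n+1)$ in dimension $n\geq 4$.
\end{abstract}

\section{Introduction}

The Blaschke-Santal\'o inequality singles out the ellipsoids as the convex
bodies of largest volume product. Its first stability version valid in
every dimension $n\geq 3$ is due to K.J. B\"or\"oczky \cite{Bor10}. The aim
of this note is a short proof of that theorem. Our general reference on
convex bodies is R. Schneider \cite{Sch14}.

We work in $\R^n$, with origin $o$, scalar product
$\langle\cdot,\cdot\rangle$, norm $\|\cdot\|$ and volume $V(\cdot)$.
The unit ball $B^n$ has volume $\kappa_n$, and $\sigma$ is the uniform
probability measure on its boundary $S^{n-1}$. For a convex body $K$, let
$h_K$ be its support function, and for $z\in{\rm int}\,K$, let
$$
K^z=\{x\in\R^n:\,\langle x-z,y-z\rangle\leq 1\mbox{ for all }y\in K\}.
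$$
The volume product of $K$ is the affine invariant
$$
P(K)=\min_{z\in{\rm int}\,K}V(K)V(K^z),
$$
and the minimizing $z$ is the Santal\'o point. W. Blaschke \cite{Bla17}
(for $n\leq 3$) and L.A. Santal\'o \cite{San49} proved that
$P(K)\leq\kappa_n^2$. That only ellipsoids give equality was shown by
J. Saint-Raymond \cite{Sai81} for symmetric bodies, and by C.M. Petty
\cite{Pet85} in general. The Banach-Mazur distance
$\delta_{\rm BM}(K,B^n)$ is the least $\lambda\geq1$ such that
$B^n\subset K'\subset\lambda B^n$ up to translations of the two balls,
for some affine image $K'$ of $K$.

\begin{theo}
\label{main}
Let $n\geq 2$ and $\varepsilon\in(0,\frac12)$. Every convex body $K$ in
$\R^n$ with $P(K)\geq(1-\varepsilon)\kappa_n^2$ satisfies
$$
\delta_{\rm BM}(K,B^n)\leq 1+\gamma\,\varepsilon^{\frac1{n+1}},
$$
where $\gamma>0$ depends only on $n$.
\end{theo}

Theorem~1.1 of \cite{Bor10} has the error term
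$\varepsilon^{\frac1{6n}}|\log\varepsilon|^{\frac16}$. It is contained in
Theorem~\ref{main}, because
$\varepsilon^{\frac1{n+1}}<2\,\varepsilon^{\frac1{6n}}|\log\varepsilon|^{\frac16}$
for $\varepsilon\in(0,\frac12)$.

The proof in \cite{Bor10} combines a quantitative reduction to symmetric
bodies of revolution with stability versions of the False Centre Theorem
and of the Brunn-Minkowski inequality. K.M. Ball and K.J. B\"or\"oczky
\cite{BaB11} raised the exponent to $\frac1{3(n+1)}$, up to a logarithmic
factor, by proving a stability version of the Prekopa-Leindler inequality
on the line. For the planar case, see M.N. Ivaki \cite{Iva15}. Recently,
K.J. B\"or\"oczky, K. Patsalos and C. Saroglou \cite{BPS26} obtained the
optimal estimate in the symmetric difference metric for $o$-symmetric
bodies, which gives the exponent $\frac1{n+1}$ for these bodies. They use
Yao-Yao partitions and the sharp stability of the Prekopa-Leindler
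inequality, due to A. Figalli, P. van Hintum and M. Tiba. The proof below
uses no stability version of any other inequality, nor does it use the
Blaschke-Santal\'o inequality or its equality case.

As observed in \cite{Bor10}, a ball with two opposite caps removed shows
that the exponent cannot exceed $\frac2{n+1}$. With a little more work we
reach this value, which appears to be new. This supplement is not needed
for Theorem~\ref{main}.

\begin{theo}
\label{sharp}
In Theorem~\ref{main}, one may replace $\varepsilon^{\frac1{n+1}}$ by
$\varepsilon^{\frac2{n+1}}$ if $n\geq4$, and by
$(\varepsilon|\log\varepsilon|)^{\frac12}$ if $n=3$.
\end{theo}

\noindent{\bf Remark: } E. Lutwak \cite{Lut91} proved that the affine
surface area satisfies $\Omega(K)^{n+1}\leq n^{n+1}V(K)^{n-1}P(K)$. Hence,
as in \cite{Bor10}, both theorems remain true under the hypothesis
$\Omega(K)^{n+1}\geq(1-\varepsilon)\kappa_n^2n^{n+1}V(K)^{n-1}$, that is,
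for the affine isoperimetric inequality.\medskip

To state the inequality behind these results, call $K$ {\it normalized} if
its centroid is $o$ and its second moments are those of $B^n$; namely,
$$
\frac1{V(K)}\int_K\langle x,u\rangle^2\,dx=\frac1{n+2}
\mbox{ \ for all $u\in S^{n-1}$}.
$$
Define the even function $w$ and the odd function $\mu$ on $S^{n-1}$ by
\begin{equation}
\label{wmu}
w(u)=\frac{h_K(u)+h_K(-u)}2,\qquad
\mu(u)=\frac{h_K(u)-h_K(-u)}{h_K(u)+h_K(-u)},
\end{equation}
so that $h_K=w(1+\mu)$.

\begin{theo}
\label{remainder}
If $K$ is a normalized convex body in $\R^n$ and
$\tau=w^{-2}-1+(n+2)\mu^2$, then
$$
\frac{\kappa_n}{V(K)}\geq\int_{S^{n-1}}w^{-n}
\left(1+n(n+2)\,\mu^2+\frac{n(n+4)}4\,\tau^2\right)d\sigma .
$$
\end{theo}

If $K=-K$, then $\mu=0$ and $\int w^{-n}d\sigma=V(K^o)/\kappa_n$. In this
case Theorem~\ref{remainder} is the Blaschke-Santal\'o inequality with a
remainder measuring the distance of $h_K$ from $1$.

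The method comes from G. Bianchi and M. Kelly \cite{BiK15}, who proved the
Blaschke-Santal\'o inequality for $o$-symmetric bodies as follows. They
restrict the Fourier transform of $1_K$ to a line, extend this restriction
to a radial function on $\R^n$, and apply the Paley-Wiener theorem and the
Cauchy-Schwarz inequality. We add two things: an extension that retains
the odd part of the restriction, and the use of Bessel's inequality in
place of the Cauchy-Schwarz inequality. Passing from a local estimate to a
global one along a monotone deformation is also a known device, see
M. Christ \cite{Chr17} and J. Dolbeault, M.J. Esteban, A. Figalli,
R.L. Frank and M. Loss \cite{DEFFL}.

Section~\ref{sectools} lists the three known facts on which
Theorem~\ref{main} rests. Theorem~\ref{remainder} is proved in
Section~\ref{secremainder} and applied to almost symmetric bodies in
Section~\ref{secalmost}. Sections~\ref{secmain} and \ref{secsharp} contain
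the proofs of Theorems~\ref{main} and \ref{sharp}. Throughout,
$\gamma_1,\gamma_2,\ldots$ are positive and depend only on $n$, and
integrals with respect to $\sigma$ are over $S^{n-1}$.

\section{Some tools}
\label{sectools}

\subsection{Isotropic position}

Normalized bodies are dilates of isotropic ones, so every convex body has
a normalized affine image. After rescaling, Theorem~4.1 of R. Kannan,
L. Lov\'asz and M. Simonovits \cite{KLS95} says that a normalized $K$
satisfies
\begin{equation}
\label{KLS}
n^{-\frac12}B^n\subset K\subset n^{\frac12}B^n.
\end{equation}
In particular, $\delta_{\rm BM}(K,B^n)\leq n$ for every convex body $K$.

\subsection{Steiner symmetrization}
\label{secSteiner}

A shadow system is a family $K_t$, where $t$ runs through an interval and
$K_t$ is the closed convex hull of $\{x+t\beta(x)v:\,x\in M\}$. Here
$v\in S^{n-1}$, the set $M\subset\R^n$ is bounded, and $\beta$ is a bounded
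real function on $M$. Theorem~1 of M. Meyer and S. Reisner \cite{MeR06}
states that if all $K_t$ have interior points, then
$1/\min_zV((K_t)^z)$ is a convex function of $t$.

We need only the standard example. For $t\in[-1,1]$, slide each chord of
$K$ parallel to $v$ along its line so that the signed distance of its
midpoint from $v^\bot$ is multiplied by $t$. The resulting convex bodies
$K_t$ form a shadow system of constant volume, continuous in the Hausdorff
metric. Here $K_1=K$, the body $K_{-1}$ is the mirror image of $K$, and
$K_0$ is the Steiner symmetral. Thus $1/P(K_t)$ is convex and equals
$1/P(K)$ at $t=\pm1$, whence $P(K_t)\geq P(K)$. Letting $t$ go from $1$ to
$0$ in each of the $n$ coordinate directions in turn produces a body
symmetric in all coordinate hyperplanes. This gives the following.

\begin{lemma}[Meyer, Reisner]
\label{path}
Every convex body $K$ can be joined to an $o$-symmetric one by a continuous
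path of convex bodies $L$ with $P(L)\geq P(K)$.
\end{lemma}

\subsection{Fourier transform}

We put $\hat g(\xi)=\int g(x)e^{i\langle x,\xi\rangle}dx$, so that
Plancherel's formula reads $\int|g|^2=(2\pi)^{-n}\int|\hat g|^2$. We use
the Paley-Wiener theorem in the following form (see L. H\"ormander
\cite{Hor90}, Theorem~7.3.1). If $G$ is entire on $\C^n$, square integrable
on $\R^n$, and
$$
|G(\zeta)|\leq C(1+\|\zeta\|)\,e^{\|\im\zeta\|}
\mbox{ \ for all $\zeta\in\C^n$}
$$
with some constant $C$, then $G=\hat g$ for a $g\in L^2(\R^n)$ vanishing
outside $B^n$.

\section{Proof of Theorem~\ref{remainder}}
\label{secremainder}

Theorem~\ref{remainder} is the average over all directions of the
following one-dimensional estimate.

\begin{lemma}
\label{Bessel}
If $Y$ is a random variable with values in $[-1,1]$, and
$F(t)=\E\,e^{itY}$, then
$$
\frac{\kappa_n}{(2\pi)^n}\int_{\R^n}|F(\|\xi\|)|^2d\xi\geq
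1+n(n+2)(\E Y)^2+\frac{n(n+4)}4\left((n+2)\E Y^2-1\right)^2 .
$$
\end{lemma}
\proof Assume that the integral is finite. For $\zeta\in\C^n$, let
$$
G(\zeta)=\E\left(\cos(sY)+i\sqrt n\,\zeta_1\,\frac{\sin(sY)}s\right),
\mbox{ \ where $s^2=\zeta_1^2+\ldots+\zeta_n^2$}.
$$
This is an entire function, since $\cos(sY)$ and $\sin(sY)/s$ are power
series in $s^2$. For $\xi\in\R^n\setminus\{o\}$, we have
$$
|G(\xi)|^2=\big(\re F(\|\xi\|)\big)^2+
\frac{n\xi_1^2}{\|\xi\|^2}\big(\im F(\|\xi\|)\big)^2 .
$$
The mean of $n\xi_1^2/\|\xi\|^2$ on any sphere centred at $o$ is $1$, and
so
\begin{equation}
\label{samenorm}
\int_{\R^n}|G(\xi)|^2d\xi=\int_{\R^n}|F(\|\xi\|)|^2d\xi .
\end{equation}
Both $\cos(sY)$ and $\sin(sY)/s=\int_0^Y\cos(sr)\,dr$ have modulus at most
$e^{|\im s|}$, and
$$
2(\im s)^2=|s^2|-\re s^2\leq
\sum_{j=1}^n\left(|\zeta_j^2|-\re\zeta_j^2\right)=2\|\im\zeta\|^2 .
$$
Hence the Paley-Wiener theorem applies, and $G=\hat g$ for some
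$g\in L^2(B^n)$. The moments of $g$ can be read off from the expansion
$G(\xi)=1+i\sqrt n\,\xi_1\E Y-\frac12\|\xi\|^2\E Y^2+O(\|\xi\|^3)$:
$$
\int g=1,\qquad \int x_1g(x)\,dx=\sqrt n\,\E Y,\qquad
\int\|x\|^2g(x)\,dx=n\,\E Y^2 .
$$
The functions $1$, $x_1$ and $\|x\|^2-\frac n{n+2}$ are orthogonal in
$L^2(B^n)$, and their squared norms are
$$
\kappa_n,\qquad\frac{\kappa_n}{n+2},\qquad
\kappa_n\left(\frac n{n+4}-\frac{n^2}{(n+2)^2}\right)
=\frac{4n\,\kappa_n}{(n+2)^2(n+4)} .
$$
By Bessel's inequality, $\kappa_n\int|g|^2$ is therefore at least the right
hand side in the lemma. By Plancherel's formula and (\ref{samenorm}), it
equals the left hand side.
\proofbox

\noindent{\it Proof of Theorem~\ref{remainder}: }
Let $X$ be uniformly distributed in $K$, with density $f=1_K/V(K)$. For
$u\in S^{n-1}$, the variable $Y=\langle X,u\rangle/w(u)-\mu(u)$ has values
in $[-1,1]$ by (\ref{wmu}). As $K$ is normalized,
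$$
\E Y=-\mu(u)\mbox{ \ and \ }(n+2)\E Y^2-1=\tau(u).
$$
Moreover, $F_u(t)=\E\,e^{itY}$ satisfies $|\hat f(tu)|=|F_u(w(u)t)|$.
Plancherel's formula and polar coordinates give
\begin{align*}
\frac{\kappa_n}{V(K)}=\kappa_n\int_{\R^n}f^2
&=\int\frac{\kappa_n}{(2\pi)^n}
\int_{\R^n}|\hat f(\|\xi\|u)|^2\,d\xi\,d\sigma(u)\\
&=\int w(u)^{-n}\frac{\kappa_n}{(2\pi)^n}
\int_{\R^n}|F_u(\|\xi\|)|^2\,d\xi\,d\sigma(u).
\end{align*}
It remains to apply Lemma~\ref{Bessel} for each $u$.
\proofbox

\section{Stability for almost symmetric bodies}
\label{secalmost}

For a convex body $K$, let $\alpha(K)=\max|\mu|$, where $\mu$ is computed
by (\ref{wmu}) after moving the centroid of $K$ to $o$. This measure of
asymmetry is affine invariant, is continuous in the Hausdorff metric, and
vanishes on symmetric bodies. We set $\alpha_0=\frac1{2(n+2)}$.

\begin{prop}
\label{almost}
Let $K$ be normalized, $\alpha(K)\leq\alpha_0$ and
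$P(K)\geq(1-\varepsilon)\kappa_n^2$, where $\varepsilon>0$. Then
$$
\int(h_K-1)^2d\sigma\leq 8n^{n+2}\varepsilon
\mbox{ \ and \ }
\max_{S^{n-1}}|h_K-1|\leq\gamma_1\varepsilon^{\frac1{n+1}} .
$$
\end{prop}
\proof Write $h=h_K$. Since $\int h^{-n}d\sigma=V(K^o)/\kappa_n$ and
$V(K)V(K^o)\geq P(K)$, the hypothesis and (\ref{KLS}) yield
\begin{equation}
\label{deficit}
\frac{\kappa_n}{V(K)}-\int h^{-n}d\sigma
\leq\varepsilon\,\frac{\kappa_n}{V(K)}\leq n^{\frac n2}\varepsilon .
\end{equation}
We have $(1-\alpha_0)^{n+2}\geq\frac12$, so Taylor's formula gives
$(1+\mu)^{-n}\leq1-n\mu+n(n+1)\mu^2$. As $w^{-n}\mu$ is odd, it follows
that
$$
\int h^{-n}d\sigma=\int w^{-n}(1+\mu)^{-n}d\sigma
\leq\int w^{-n}\left(1+n(n+1)\mu^2\right)d\sigma .
$$
The coefficient of $\mu^2$ here is smaller than the one in
Theorem~\ref{remainder}. Subtracting, and using (\ref{deficit}) and
$w\leq\sqrt n$, we obtain
$$
\int(\mu^2+\tau^2)\,d\sigma\leq n^n\varepsilon .
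$$
The first claim follows, because $(n+2)\mu^2\leq\frac12|\mu|$ and hence
$$
|h-1|\leq|w^2-1|+w|\mu|=w^2|\tau-(n+2)\mu^2|+w|\mu|\leq2n(|\tau|+|\mu|).
$$

Let $\delta=\max|h-1|$. By (\ref{KLS}), $\delta\leq\sqrt n$ and $h$ is
$\sqrt n$-Lipschitz. Thus $|h-1|\geq\delta/2$ on a spherical cap of radius
$\delta/(2\sqrt n)$, and $\int(h-1)^2d\sigma\geq\gamma_2\delta^{n+1}$.
This proves the second claim.
\proofbox

\section{Proof of Theorem~\ref{main}}
\label{secmain}

Define $\varepsilon_0$ by
$\gamma_1\varepsilon_0^{1/(n+1)}=\alpha_0/2$. Since
$\delta_{\rm BM}(K,B^n)\leq n$, only the case $\varepsilon<\varepsilon_0$
needs proof.

No convex body $L$ with $P(L)\geq(1-\varepsilon)\kappa_n^2$ has
$\alpha(L)=\alpha_0$. Indeed, after normalizing such an $L$,
Proposition~\ref{almost} would give $|h_L-1|<\alpha_0/2$, and then
$\alpha(L)<\alpha_0$ by (\ref{wmu}). Along the path of Lemma~\ref{path},
the continuous function $\alpha$ therefore omits the value $\alpha_0$. It
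ends at $0$, so $\alpha(K)<\alpha_0$.

Now normalize $K$, and let $\delta=\max|h_K-1|$. By
Proposition~\ref{almost}, we have
$\delta\leq\gamma_1\varepsilon^{1/(n+1)}<\frac12$. From
$(1-\delta)B^n\subset K\subset(1+\delta)B^n$ we conclude that
\begin{equation}
\label{BM}
\delta_{\rm BM}(K,B^n)\leq\frac{1+\delta}{1-\delta}\leq1+4\delta
\leq 1+4\gamma_1\varepsilon^{\frac1{n+1}} .
\end{equation}
This completes the proof of Theorem~\ref{main}.
\proofbox

\noindent{\bf Remark: } Lemma~\ref{path} serves only to show that
$\alpha(K)\leq\alpha_0$, and is superfluous for symmetric bodies. It could
be replaced by compactness and the equality case in \cite{Pet85}, but
then $\gamma$ would no longer be computable from the proof.

\section{Proof of Theorem~\ref{sharp}}
\label{secsharp}

We upgrade the $L^2$ estimate to a gradient estimate, and then interpolate
in the spirit of the work of B. Fuglede \cite{Fug89} on the isoperimetric
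inequality. Two further classical inequalities are needed. In both,
$\nabla$ is the gradient on the sphere. First, for $h=h_K$,
\begin{equation}
\label{AF}
\left(\frac{V(K)}{\kappa_n}\right)^{\frac2n}\leq
\frac{V(K,K,B^n,\ldots,B^n)}{\kappa_n}
=\int\left(h^2-\frac{\|\nabla h\|^2}{n-1}\right)d\sigma .
\end{equation}
This is a consequence of the Alexandrov-Fenchel inequality, combined with
the usual formula for this mixed volume (see \cite{Sch14}; the formula
passes from smooth to general bodies by approximation). Second, the Sobolev
inequality on the sphere (W. Beckner \cite{Bec93}) states that a Lipschitz
function $\varphi$ satisfies
\begin{equation}
\label{Sobolev}
\left(\int|\varphi|^pd\sigma\right)^{\frac2p}\leq
\int\varphi^2d\sigma+\frac{p-2}{n-1}\int\|\nabla\varphi\|^2d\sigma
\end{equation}
whenever $2\leq p<\infty$ and $(n-3)p\leq2(n-1)$.

As in Section~\ref{secmain}, we may assume that
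$\varepsilon<\varepsilon_0$ and that $K$ is normalized. Then
$\varphi=h-1$ satisfies $\int\varphi^2d\sigma\leq8n^{n+2}\varepsilon$ and
$\delta=\max|\varphi|<\frac12$. Let $a=\int\varphi\,d\sigma$. By
(\ref{deficit}) and Taylor's formula,
$\kappa_n/V(K)\leq1-na+\gamma_3\varepsilon$. Since
$t^{-2/n}\geq1-\frac2n(t-1)$ for $t>0$, the left hand side of (\ref{AF}) is
at least $1+2a-\gamma_3\varepsilon$. On the other hand,
$\int h^2d\sigma=1+2a+\int\varphi^2d\sigma$. Hence (\ref{AF}) yields
\begin{equation}
\label{gradient}
\int\|\nabla\varphi\|^2d\sigma\leq\gamma_4\varepsilon .
\end{equation}

For $u,v\in S^{n-1}$, choose $x\in K$ with $\langle x,u\rangle=h(u)$. Then
$\|x-u\|^2\leq(1+\delta)^2-2(1-\delta)+1\leq9\delta$, and so
$$
h(u)-h(v)\leq\langle x-u,u-v\rangle+\langle u,u-v\rangle
\leq3\sqrt\delta\,\|u-v\|+\tfrac12\|u-v\|^2 .
$$
The same bound holds with $u$ and $v$ interchanged. Consequently
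$|\varphi|\geq\delta/2$ on a cap of radius $\sqrt\delta/7$, whose measure
is at least $\gamma_5\delta^{(n-1)/2}$ with $\gamma_5\leq 1$. Together with
(\ref{Sobolev}) and (\ref{gradient}), this gives
$$
\delta^{2+\frac{n-1}p}\leq\gamma_6\,p\,\varepsilon
$$
for every admissible $p$.

If $n\geq4$, the choice $p=\frac{2(n-1)}{n-3}$ gives
$\delta^{\frac{n+1}2}\leq\gamma_7\varepsilon$. If $n=3$, we may assume that
$\delta\geq\varepsilon$, and we take $p=2+|\log\varepsilon|$. Then
$\delta^{2/p}\geq e^{-2}$, so
$\delta^2\leq\gamma_8\,\varepsilon|\log\varepsilon|$. In both cases,
Theorem~\ref{sharp} follows from the bound
$\delta_{\rm BM}(K,B^n)\leq1+4\delta$ in (\ref{BM}).
\proofbox

\end{document}
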